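\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\pl}{\preccurlyeq}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Spg}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
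\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Exceptional primes of abelian varieties via descent on subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a principally polarized abelian variety of dimension $g$ over a number
field of degree $d$, whose mod $p$ Galois image contains $\Spg_{2g}(\F_p)$ for
all large $p$. We show that the number of primes at which this containment fails
is bounded in terms of $g$ and $d$ alone. Nothing is assumed about the reduction
of the abelian variety. The proof uses two results from recent preprints:
Vojta's inequality for points of bounded degree, and a zero-free half-plane for
Dedekind zeta functions. It is a descent, in which a bounded number of
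exceptional primes confines the moduli point to a subvariety of smaller
dimension and of controlled degree and height.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a
number field $K$. Call a prime $p$ \emph{exceptional} for $A$ if the image of
$\rho_{A,p}\colon\Gal_K\to\GSp_{2g}(\F_p)$ does not contain $\Spg_{2g}(\F_p)$.
Serre \cite{Ser72} proved that a non-CM elliptic curve has finitely many
exceptional primes and asked for a bound independent of the curve; Mazur's
Program~B \cite{Maz} asks for all the images. Over $\Q$, the $7$-adic
classification was completed by Arango-Pi\~neros and Zureick-Brown \cite{APZB}
and the $11$-adic one by Jaswal \cite{Jas}, and the primes $19,23,29,31$ were
treated by Balakrishnan, M\"uller and Vonk \cite{BMV}. A positive answer to
Serre's question has now been announced by Alp\"oge and a collaborator (see
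\cite[\S1.4]{Tur}), and Turca\c{s} \cite{Tur} has deduced one from the
Bombieri--Lang conjecture. This paper is about the same question in higher
dimension.

Turca\c{s} turns an exceptional prime of an elliptic curve $E$ into many
polarized surfaces isogenous to $E^2$, over a field of bounded degree. For
$g\ge3$ an exceptional prime need not give any new isogeny: the subgroup
$\mathrm{GL}_2(\F_p)\otimes\mathrm{SO}_3(\F_p)$ of $\GSp_6(\F_p)$ is absolutely
irreducible, and so are its subgroups of bounded index. The results known to us
that exclude all such groups either depend on the height of $A$ \cite{Zyw}, or
fix a one-parameter family and allow finitely many exceptions for each prime
\cite{CT,EHK}. Our main result is uniform in the abelian variety and in the
field.

\begin{mainthm}\label{thm:main}
For all $g\ge2$ and $d\ge1$ there is a constant $C(g,d)$ with the following
property. Let $A$ be a principally polarized abelian variety of dimension $g$
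over a number field of degree at most $d$. If $A$ has finitely many exceptional
primes, then it has at most $C(g,d)$ of them.
\end{mainthm}

\begin{maincor}
Let $g\ge3$ be odd, or let $g\in\{2,6\}$. Let $A$ be a principally polarized
abelian variety of dimension $g$ over a number field of degree at most $d$, with
$\End(A_{\Qbar})=\Z$. Then the $p$-adic Galois image of $A$ contains
$\Spg_{2g}(\Z_p)$ for all but at most $C(g,d)+2$ primes $p$.
\end{maincor}
\begin{proof}
By Serre \cite{Ser86}, $A$ has finitely many exceptional primes, and for $p\ge5$
a closed subgroup of $\Spg_{2g}(\Z_p)$ that surjects onto $\Spg_{2g}(\F_p)$ is
the whole group. Apply this to the closure of the commutator subgroup of the
image.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} bounds the number of exceptional primes and not their
size, so it falls short of the full analogue of Serre's question. Our proof does
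not compute $C(g,d)$.
\end{remark}

\subsection*{The two inputs}
Besides older results, we use the following two statements. Both come from
preprints of late 2026, and each is used exactly once.

\begin{theorem}[Vojta's inequality; {\cite[Theorem A]{OpeV}}]\label{thm:V}
Let $W$ be a smooth projective geometrically integral variety of general type
over a number field $k$, let $h$ be a height attached to an ample line bundle,
and let $r\ge1$. There are a proper closed subset $W_0\subset W$ and a constant
$C$ such that
\[
h(P)\le C\bigl(1+\log\lvert\disc k(P)\rvert\bigr)
\]
for all $P\in(W\setminus W_0)(\Qbar)$ with $[k(P):k]\le r$.
\end{theorem}

This is a weak form of the cited theorem: the divisor is empty, and we have used
that the canonical bundle is big. See \cite[\S1]{BMV} for its formal
verification.

\begin{theorem}[{\cite[Theorem 17.1]{Liu}}, extending \cite{OpeZ}]\label{thm:Z}
There is $\theta\in(1/2,1)$ such that no Dedekind zeta function vanishes in the
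half-plane $\operatorname{Re}s>\theta$.
\end{theorem}

\subsection*{Summary of the proof}
A sequence of counterexamples gives a Zariski dense set of rational points $x$
on one fixed variety $X$. An exceptional prime $p$ lifts $x$ to a rational point
of a cover of $X$. We cannot usefully apply Theorem~\ref{thm:V} to that cover,
since we would need its constants to be polynomial in $p$. We apply it to a
single fixed cover instead. There are five steps.

\begin{enumerate}[leftmargin=*,itemsep=0.4em]
\item \textbf{Small sections (Section~\ref{sec:small}).} If a divisor has small
degree compared with the variety, some section vanishes to high order along it.
We find one whose degree and height are polynomial in the data.
\item \textbf{The family (Section~\ref{sec:family}).} By Vojta's inequality, a
positive proportion of the height of $x$ comes from primes where the inertia is
a fixed nontrivial element of the monodromy. At those primes, a rational lift of
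$x$ must meet a divisor of very small relative degree on the cover.
\item \textbf{A Frobenius criterion (Section~\ref{sec:frob}).} For a subvariety
$Z$ through $x$, the product of the primes where the monodromy of $Z$ is smaller
than that of $X$ is polynomial in the degree and height of $Z$.
\item \textbf{The descent (Section~\ref{sec:descent}).} If $p$ is exceptional
for $x$ but not for $Z$, then steps (1) and (2) put $x$ on a proper subvariety
of $Z$, of degree and height polynomial in $p$ and in those of $Z$.
\item \textbf{Counting the primes (Section~\ref{sec:proof}).} By step (3), each
descent uses up a bounded number of exceptional primes. After at most $\dim X$
descents $Z=\{x\}$, and step (3) bounds the number of those that remain.
\end{enumerate}

\subsection*{Notation}
Heights are absolute and logarithmic. Unless stated otherwise, subvarieties are
closed, defined over $\Q$ and irreducible over $\Q$. For $b\ge1$ we write
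$a\pl b$ if $a\le Cb^{C}$, where $C$ depends only on fixed data. In
Section~\ref{sec:small} these are the numbers of variables. Afterwards they also
include $g$, $d$, the variety $X$ and one auxiliary prime $\ell$, but never $p$,
$x$ or $Z$. \emph{Bounded} means bounded in terms of the fixed data. For odd $p$
we put $G_p=\PGSp_{2g}(\F_p)$ and $S_p=\PSp_{2g}(\F_p)$. The group $S_p$ is
simple, with automorphism group $G_p$. Every power of $S_p$ is generated by
elements of order $p$, so it has no proper subgroup of index less than $p$.

\section{Small sections}\label{sec:small}

\subsection{Sizes}
The \emph{size} of a polynomial over $\Qbar$ is the maximum of $1$, its degree
and the height of its coefficients. The size $\|Z\|$ of an equidimensional
closed subset $Z\subset\PP^N$ is the maximum of its degree and the height of its
Chow form. We use the following standard consequences of the arithmetic B\'ezout
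theorem and of the theory of Chow forms \cite{BGS,KPS}, always in a bounded
number of variables.
\begin{enumerate}[label=(S\arabic*)]
\item A subvariety $Z$ is the zero set of integral forms of size $\pl\|Z\|$. The
zero set of a family of forms of size at most $\Delta$ has $\pl\Delta$
components, each of size $\pl\Delta$.
\item The closure of the image of $Z$ under a rational map given by forms of
size at most $\Delta$ has size $\pl\Delta\|Z\|$.
\end{enumerate}

\begin{definition}
A \emph{cover} is a normal integral $\Q$-scheme $V$ with a finite morphism to
$\PP^N$. We write $L$ for the pullback of $\mathcal O(1)$ and $x_0,\dots,x_N$
for the coordinates. A section $s\in H^0(V,kL)$ is a function on the affine cone
$\operatorname{Spec}\bigoplus_jH^0(V,jL)$. Its \emph{size} is the maximum of $k$
and the size of the projective closure of the image of the cone under
$(x_0,\dots,x_N,s)$. The cover \emph{has size at most $\Delta$} if some section
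$u$ of size at most $\Delta$, after dehomogenization, generates $\Q(V)$ over the
function field of the image of $V$.
\end{definition}

The joint image of the cone under the coordinates and boundedly many sections is
a component of the set defined by the equations of the separate images. So
monomials of degree $\le\Delta$ in boundedly many sections of size $\le\Delta$
have size $\pl\Delta$. Similarly, if $V'\to V$ is a finite morphism of covers
and $V'$ has image $Z\subset\PP^N$, then a section of size $\le\Delta$ pulls
back to one of size $\pl\Delta\|Z\|$.

Let $V$ have dimension $m\ge1$ and size at most $\Delta$. Choose linear forms
$t_0,\dots,t_m$ in the $x_i$, with integer coefficients $\pl\Delta$ and without
common zero on $V$. After adding to $u$ a form of size $\pl\Delta$, we may
assume that $u$ generates the function field of the cone over $\Q(t)$. Its
minimal polynomial $P(t,u)$ is monic in $u$, of degree $R=L^m$, and has size
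$\pl\Delta$. If $\delta(t)$ is its discriminant, every section is uniquely
\begin{equation}\label{eq:standard}
G(t,u)/\delta(t),\qquad G\in\Q[t,u],\quad \deg_uG<R.
\end{equation}
We call this a \emph{standard form} of $V$. The same construction for a
subvariety $Z$, with $u$ a linear form, shows that $Z$ is smooth where
$\delta\ne0$. Hence:
\begin{enumerate}[label=(S\arabic*),start=3]
\item The singular locus of $Z$ lies in the zero set of a form in $t$, of size
$\pl\|Z\|$, that does not vanish on $Z$.
\end{enumerate}

\subsection{Three lemmas}
Let $V$ be a cover of dimension $m\ge1$ and size at most $\Delta$, and let $E$
be an effective Cartier divisor on $V$, possibly zero.

\begin{lemma}\label{lem:basis}
Suppose that $k\le\Delta$ and that $E\le\dv(F)$ for a form $F$ of size at most
$\Delta$ not vanishing on $V$. Then $H^0(V,kL-E)$ has a basis of elements
\eqref{eq:standard} with $G$ of size $\pl\Delta$. If $kL-E$ is globally
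generated, it is generated by $m+1$ sections of size $\pl\Delta$.
\end{lemma}
\begin{proof}
Let $\Theta\subset\PP^m$ be the reduced hypersurface $\delta\cdot\Norm(F)=0$.
For $G$ of the appropriate weighted degree, $G/\delta$ lies in $H^0(V,kL-E)$ if
and only if
\[
\ord_wG\ge n_w:=\ord_w\delta+\operatorname{mult}_wE
\]
for every prime divisor $w$ of $V$ above $\Theta$. Here $n_w\pl\Delta$.

Consider a line meeting $\Theta$ transversally at smooth points. Near an
intersection point, $V\to\PP^m$ is analytically a disjoint union of maps
$(z_1,\dots,z_m)\mapsto(z_1^e,z_2,\dots,z_m)$. So each branch of $P=0$ over the
line at that point is an arc transversal to some $w$, and the inequality implies
that $G$ vanishes to order at least $n_w$ on this arc. Conversely, let
$G\in\Q[t,u]$ violate one of the inequalities. If the line is transversal to the
reduced hypersurface $\Theta\cup\{\Norm(G)=0\}$, then $G$ has order exactly
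$\ord_wG$ on these arcs. That hypersurface has degree $\pl\Delta$, so such a
line can be drawn through two points with integer coordinates $\pl\Delta$.

Our space is therefore cut out by the vanishing of $\pl\Delta$ initial
coefficients of $G$ on branches over such lines. By the quantitative Eisenstein
theorem \cite{Sch}, applied to the Puiseux expansions of $u$, these are linear
equations of height $\pl\Delta$. They form a Galois stable system in $\pl\Delta$
unknowns. By Cramer's rule, the reduced echelon basis of the solutions, which is
rational, has height $\pl\Delta$.

Integer combinations of this basis with coefficients $\pl\Delta$ have size
$\pl\Delta$, by (S2). For the last assertion, choose $m+1$ of them in
succession, each nonzero on all of the $\pl\Delta$ components of the common zero
locus of the previous ones.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $s_0,\dots,s_r,f\in H^0(V,kL-E)$ have size at most $\Delta$, with $r$
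bounded, and suppose that the $s_i$ generate $kL-E$. There is an integer $n\ge1$
with $\log n\pl\Delta$ such that $nf$ satisfies a monic homogeneous equation
over $\Z[s_0,\dots,s_r]$, and $|f|\le n\max_i|s_i|$ at all complex points of the
cone.
\end{lemma}
\begin{proof}
The image of the morphism $(s_0:\dots:s_r:f)$ has size $\pl\Delta$ and misses
$(0:\dots:0:1)$. By (S1), some integral form of size $\pl\Delta$ vanishes on the
image and not at that point. This is a relation $af^e+\dots=0$ with
$a\in\Z\setminus\{0\}$. Take for $n$ a multiple of $a$ exceeding the sum of the
absolute values of its coefficients.
\end{proof}

\begin{lemma}\label{lem:exists}
For positive integers $m,c,s$ there is $\varepsilon=\varepsilon(m,c,s)>0$ such
that the following holds. If $V$ is geometrically integral, $(cL+E)|_E$ is
globally generated and $L^{m-1}\cdot E\le\varepsilon L^m$, then
$H^0(V,kL-skE)\ne0$ for some $k\ge1$ with $k\pl\Delta$.
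\end{lemma}
\begin{proof}
We may work over $\Qbar$. Let $u$ have degree $k_0\ge1$ in a standard form, and
put $k=2Rk_0$. The products of $1,u,\dots,u^{R-1}$ with monomials in $t$ give
\[
h^0(V,kL)\ge R\,(k/2)^m/m!.
\]
Write $E=\sum\mu_ww$, and let $\mu$ be a common multiple of the $\mu_w$. For
$\tau\in\mu^{-1}\Z_{\ge0}$, let $I_\tau$ be the space of sections of $kL$ with
divisor at least $\tau E$. Then $I_\tau/I_{\tau+1/\mu}$ embeds in the sum, over
the $w$ with $\tau\mu_w\in\Z$, of the spaces
\[
I_{\tau,w}=I_\tau/\{f\in I_\tau:\ord_wf>\tau\mu_w\}.
\]
Let $\tau<sk$ and put $k'=(1+cs)k$. If $I_{\tau,w}\neq0$, division by a nonzero
element identifies it with a space of rational functions on $w$. On a resolution
of $w$ and of this linear system, let $M$ be its moving part. A product of $\mu$
elements of $I_\tau$ restricts to a section of $(\mu kL-\mu\tau E)|_w$, so
$k'L-M$ is $\Q$-effective. If the image of the linear system has dimension $e$,
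its degree is at most $M^eL^{m-1-e}\le k'^e(L^{m-1}\cdot w)$, because $M$ and
$L$ are nef. A nondegenerate variety has degree greater than its codimension, so
\[
\dim I_{\tau,w}\le k'^e(L^{m-1}\cdot w)+e\le m\,k'^{m-1}(L^{m-1}\cdot w).
\]
Each $w$ occurs for $sk\mu_w$ values of $\tau$. The codimension of $I_{sk}$ is
thus at most $ms(1+cs)^{m-1}\varepsilon Rk^m$, which is less than $h^0(V,kL)$
for small $\varepsilon$.
\end{proof}

\section{The family}\label{sec:family}

\subsection{The moduli points}
Let $\cM$ be the open part of the coarse moduli space of principally polarized
abelian varieties of dimension $g$ over $\Z[1/2]$ on which the automorphism
group is $\{\pm1\}$. Over $\cM[1/p]$, the symplectic similitudes
$\F_p^{2g}\to A[p]$ modulo scalars form a $G_p$-torsor. Let $\cM^{(d)}$ be the
quotient by the symmetric group $\fS_d$ of the complement of the diagonals in
$\cM^d$. We obtain representations
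\[
\rho_p\colon\pi_1\bigl(\cM^{(d)}[1/p]\bigr)\to G_p\wr\fS_d.
\]
Over $\CC$, they are the reductions of a single topological monodromy
representation with values in $\PSp_{2g}(\Z)\wr\fS_d$.

If $A/K$ has finitely many exceptional primes, then $\End(A_{\Qbar})=\Z$, so $A$
defines a point $\xi\in\cM(\Qbar)$. A prime $p>\max(3,[K:\Q])$ is exceptional if
and only if the image of $\Gal_{\Q(\xi)}$ in $G_p$ does not contain $S_p$.

\emph{From now on we assume that Theorem~\ref{thm:main} fails.} After decreasing
$d$, there is then a sequence of points $\xi_i$ of degree exactly $d$ whose sets
of exceptional primes are finite, with cardinalities tending to infinity. The
conjugates of $\xi_i$ define a point $\mathbf x_i\in\cM^{(d)}(\Q)$. Choose a
minimal subvariety containing infinitely many of the $\mathbf x_i$, and let $U$
be its smooth locus. It is geometrically irreducible, of positive dimension.
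Passing to a subsequence, all the $\mathbf x_i$ lie in $U$, and every proper
closed subset contains only finitely many of them. Note that $\Gal_\Q$ acts
transitively on $\{1,\dots,d\}$ at each $\mathbf x_i$.

\subsection{Primes of ramification}
Let $X\subset\PP^N$ be a smooth compactification of $U$ whose boundary $D$ has
simple normal crossings. Choose an even integer $n_0$ such that $X$, $D$ and
$U\to\cM^{(d)}$ spread out over $\Z[1/n_0]$, with $X$ smooth and $D$ a relative
simple normal crossings divisor. For $x\in U(\Q)$, a component $B$ of $D$ and
$a\ge1$, let $\Sigma(x,B,a)$ be the set of primes $q\nmid n_0$ at which $x$
meets $B$ with multiplicity $a$ and meets no other component of $D$. Call
$(B,a)$ \emph{ramified} if $\gamma^a\ne1$ for the topological monodromy $\gamma$
around each geometric component of $B$.

\begin{proposition}\label{prop:ram}
One can choose $X$ and $n_0$, and constants $a_0$ and $\kappa>0$, so that for
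all but finitely many points $x=\mathbf x_i$ there is a ramified pair $(B,a)$
with $a\le a_0$ and
\[
\sum_{q\in\Sigma(x,B,a)}\log q\ge\kappa\,h(x).
\]
\end{proposition}
\begin{proof}
Fix a prime $\ell_0>12gd$, which we may assume divides $n_0$. Let $U'\to U$ be
the connected \'etale cover cut out by $\rho_{\ell_0}$. Each geometric component
of $U'$ is quasi-finite over $\mathcal A_g(\ell_0)^d$, hence over
$\mathcal A_{gd}(\ell_0)$. By Brunebarbe \cite[Theorem 1.4]{Bru}, every
subvariety of the latter is of general type, so these components are too.

Apply Theorem~\ref{thm:V} to a smooth compactification of $U'$ that maps to $X$,
over its field of constants. A point above $x$ has bounded degree, so its
discriminant is bounded by a fixed power of the product of the ramified primes.
Thus, for almost all of our points,
\begin{equation}\label{eq:szpiro}
h(x)\le C\Bigl(1+\sum\nolimits_q\log q\Bigr),
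\end{equation}
summed over the primes $q\nmid n_0$ at which the specialization of
$\rho_{\ell_0}$ at $x$ ramifies. At such a prime $x$ meets $D$, with total
multiplicity $a_q\ge1$. Since $\sum a_q\log q\ll h(x)+1$, we may drop the primes
with $a_q>a_0$ from \eqref{eq:szpiro}, for a large constant $a_0$, at the cost
of increasing $C$.

Blowing up the intersection of two components of $D$ does not increase $a_q$,
computed with the reduced boundary. It decreases $a_q$ if $x$ meets both
components at $q$. Make one round of such blow-ups, one for each pair of
components, and repeat $a_0$ times. On the resulting $X$, at each remaining
prime, $x$ meets only one component $B$, with multiplicity $a\le a_0$. On $U$,
the new height is at most a constant times the old one plus a constant, so
\eqref{eq:szpiro} persists. By Abhyankar's lemma \cite[XIII, \S5]{SGA},
ramification at $q$ means that the ramification index of $U'$ along $B$ does not
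divide $a$. Hence $(B,a)$ is ramified. There are finitely many pairs, and
$h(\mathbf x_i)\to\infty$; the proposition follows.
\end{proof}

We fix this $X$ and discard the finitely many points for which the proposition
fails. We also fix $c\ge1$ such that $\mathcal O_X(c)\otimes\mathcal O(\pm B)$
is globally generated for each component $B$ of $D$.

\subsection{The groups}
For a subvariety $Z\subset X$ meeting $U$, possibly a closed point, let
$\Pi_p(Z)$ be the image under $\rho_p$ of the fundamental group of the smooth
locus of $Z\cap U$. Let $\Pi_p^{\geo}(Z)$ be the image of the geometric
fundamental group. Put $\Pi_p=\Pi_p(X)$. Up to conjugacy,
$\Pi_p(z)\subset\Pi_p(Z)\subset\Pi_p$ for every smooth point $z$ of $Z\cap U$.

Let $\cN_p$ be the normal subgroup of $\Pi_p$ generated by the elements of
$p$-power order. If $p$ is large, and in particular not exceptional for $\xi_1$,
then $\cN_p$ is a subgroup of $S_p^d$ that surjects onto each factor. Such a
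subgroup is a product of twisted diagonals, indexed by the blocks of a partition
of $\{1,\dots,d\}$. So $\cN_p\cong S_p^{\beta_p}$, where $\beta_p$ is the number
of blocks. Put $\beta=\limsup_p\beta_p$. \emph{From now on $p$ and $\ell$ denote
primes exceeding a fixed constant $p_0$}, large enough that this description
holds and that $\beta_p\le\beta$. We shall enlarge $p_0$ finitely many times,
before $\ell$ is chosen.

\begin{definition}
The subvariety $Z$ is \emph{full at $p$} if $\Pi_p(Z)\supset\cN_p$.
\end{definition}

If $p$ is exceptional for $\xi_i$, then $\mathbf x_i$ is not full at $p$.

\begin{lemma}\label{lem:centralize}
Let $\gamma\ne1$ lie in the topological monodromy group of $U$. There are only
finitely many $p$ such that $\cN_p\subset\Pi_p^{\geo}(X)$ and $\gamma$
centralizes $\cN_p$ modulo $p$.
\end{lemma}
\begin{proof}
Suppose that there are infinitely many. Let $\Lambda$ be the intersection of the
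topological monodromy group with $\PSp_{2g}(\Z)^d$. For these $p$, its reduction
lies in $S_p^d$ and contains $\cN_p$. It is therefore a power of $S_p$, and so
equals $\cN_p$. It follows that $\gamma$ commutes with $\Lambda$.

If $\gamma$ has trivial image in $\fS_d$, it is trivial modulo all these $p$,
which is absurd. So $\gamma$ sends some index $i$ to $j\neq i$. On a finite
\'etale cover of $U_\CC$ carrying the $d$ abelian schemes $A_1,\dots,A_d$, it
then gives an isomorphism of symplectic local systems
$H_1(A_i,\Z)\cong H_1(A_j,\Z)$, after a further cover to remove signs. These
local systems are absolutely irreducible, as one sees modulo a large $p$ from
our set. By the theorem of the fixed part, the flat homomorphisms form a Hodge
structure of weight $0$. It has rank one, hence type $(0,0)$. So $A_i\cong A_j$
as polarized abelian schemes, contrary to the definition of $\cM^{(d)}$.
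\end{proof}

\begin{lemma}\label{lem:fixed}
Let $H\subset\Pi_p$ permute the simple factors of $\cN_p$ transitively, and
suppose that $H\not\supset\cN_p$. If $\gamma\in\Pi_p$ does not centralize
$\cN_p$, then it fixes a proportion at most $2p^{-1/4}$ of the points of each
$\cN_p$-orbit in $\Pi_p/H$.
\end{lemma}
\begin{proof}
Let $\varphi(\alpha)$ be the proportion of the orbit fixed by $\alpha$. No
conjugate of $H$ contains a simple factor of $\cN_p$. By Liebeck and Saxl
\cite[Theorem 1]{LS}, a nontrivial element of $S_p$ fixes a proportion at most
$4/(3p)$ of the points in a nontrivial transitive action. So
$\varphi(\alpha)\le4/(3p)$ if $\alpha\ne1$ lies in a simple factor.

For $\alpha\in\Pi_p$ and a subgroup $T\subset\cN_p$, the Cauchy--Schwarz
inequality, applied to the $T$-translates of the fixed set of $\alpha$, gives
\[
\varphi(\alpha)^2\le\frac1{\#T}\sum_{n\in T}\varphi(\alpha^{-1}n\alpha n^{-1}).
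\]
If $1\ne\alpha\in\cN_p$, take for $T$ a simple factor not centralized by
$\alpha$. The commutators lie in $T$, and a proportion at most $1/p$ of them is
trivial. So $\varphi(\alpha)^2\le3/p$. Now take $\alpha=\gamma$ and $T=\cN_p$ to
get $\varphi(\gamma)^2\le\sqrt{3/p}+1/p$.
\end{proof}

\subsection{The covering varieties}
For $H\subset\Pi_p$, let $\pi\colon Y_H\to X$ be the normalization of $X$ in the
\'etale cover of $U$ with fiber $\Pi_p/H$. Over a small polydisc adapted to $D$,
each component of $Y_H(\CC)$ is a quotient of the cover obtained by extracting
roots of the boundary coordinates. So $Y_H$ has quotient singularities, and the
prime divisors $w$ above a given component $B$ of $D$ are pairwise disjoint.
Write $\pi^*B=\sum e_ww$. A \emph{part} of $\pi^*B$ is a sum of some of the
terms $e_ww$, possibly empty. A part $E$ is Cartier, and $E|_E=(\pi^*B)|_E$.

\begin{lemma}\label{lem:covers}
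\begin{enumerate}
\item There is $k_1$, independent of $p$ and $H$, such that
$\pi_*\mathcal O(-E)\otimes\mathcal O_X(k_1)$ is globally generated for every
part $E$.
\item The cover $Y_H$ has size $\pl p$.
\item If $Z$ meets $U$, the normalization of any component of $\pi^{-1}(Z)$
dominating $Z$ has size $\pl p\|Z\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For rational numbers $|\theta_w|\le1$, the divisor
$cL+\sum_{w\mid B}\theta_we_ww$ is nef. Indeed, its degree on a curve outside
$\pi^{-1}(B)$ is at least that of $cL-\pi^*B$, and its degree on a curve in $w$
is that of $cL+\theta_w\pi^*B$. We have $K_{Y_H}=\pi^*(K_X+D)-D'$, where $D'$ is
the reduced preimage of $D$. Hence $kL-E-K_{Y_H}$ is ample for all $k$ beyond a
bound depending only on $X$. By Kawamata--Viehweg vanishing, $kL-E$ has no
higher cohomology for these $k$. Castelnuovo--Mumford regularity gives (1).

(2) Fix a projective model $\mathcal A$ of the product of the $d$ abelian
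varieties over a variety generically finite over $X$. After shrinking the base,
fix also a complete system of addition laws. Near the generic point of a
component of $\mathcal A[p]$, multiplication by $p$ is a composite of
$O(\log p)$ addition laws, so it is given by polynomials of size $\pl p$. By
(S1), the components of $\mathcal A[p]$ and of its $2gd$-th fiber power have
size $\pl p$.

Let $\Q(t)$ be the function field of a fixed linear Noether normalization of
$X$. By (S2), the $p$-division field $\mathcal F$ of $\mathcal A$ is generated
over $\Q(t)$ by an element $v$ whose minimal polynomial has size $\pl p$. We may
take $v$ integral over $\Q[t]$. The field $\Q(Y_H)$ lies in $\mathcal F$, and it
is generated over $\Q(t)$ by $u=\Norm_{\mathcal F/\Q(Y_H)}(n-v)$ for all but
$\pl p$ integers $n$. Take $|n|\pl p$. The conjugates of $u$ are products of
$\pl p$ conjugates of $n-v$. Estimating their growth at infinity, and their
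absolute values on the unit polydisc at each place, shows that the minimal
polynomial of $u$ has size $\pl p$. It remains to homogenize $u$.

(3) By (1), the sections of $k_1L$ separate the points of each geometric fiber
over $U$. Some combination of the basis of Lemma~\ref{lem:basis}, with integer
coefficients $\pl p$, separates the points of the geometric generic fiber over
$Z$. Take its pullback.
\end{proof}

\section{A Frobenius criterion}\label{sec:frob}

For an element of $\GSp_{2g}$ with multiplier $\nu$ and eigenvalues
$\alpha_i,\nu/\alpha_i$, put
\[
\Phi_r=\nu^{e}\prod_{\substack{0\ne n\in\Z^g\\ |n_i|\le r}}
\Bigl(\prod_{i=1}^g(\alpha_i^2/\nu)^{n_i}-1\Bigr).
\]
We choose $e$ so that $\Phi_r$ is an integral polynomial in $\nu$ and in the
coefficients of the characteristic polynomial.

\begin{lemma}\label{lem:groups}
There is $r=r(g)\ge2$ with the following property. If $p>r$ and
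$\Gamma\subset\GSp_{2g}(\F_p)$ does not contain $\Spg_{2g}(\F_p)$, then either
$\Phi_r$ vanishes on $\Gamma$, or some subgroup of index at most $r$ in $\Gamma$
is not absolutely irreducible.
\end{lemma}
\begin{proof}
Otherwise choose a counterexample $(p_r,\Gamma_r)$ for each $r$. By Larsen and
Pink \cite[Theorem 0.5]{LP}, there is a representation of $\PGSp_{2g}$ over $\Z$
such that a subgroup of $G_p$ not containing $S_p$ stabilizes a subspace over
$\overline\F_p$ that is not stable under $\PGSp_{2g}$. So an ultraproduct of the
$\Gamma_r$ lies in a proper closed subgroup $\mathbf H\subset\GSp_{2g}$,
containing the scalars, over an algebraically closed field of characteristic
zero.

If $\mathbf H^\circ$ is reducible, some nonzero proper subspace has a finite
$\mathbf H$-orbit. By \L o\'s's theorem, the second alternative holds for almost
all $r$. If $\mathbf H^\circ$ is irreducible, it is the product of the scalars
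and a proper semisimple subgroup of $\Spg_{2g}$. This subgroup has rank less
than $g$, because those of rank $g$ are products of symplectic groups, which are
reducible. So a nontrivial character of a maximal torus of $\GSp_{2g}$ is
trivial on a maximal torus of $\mathbf H^\circ$. A fixed power of every element
of $\mathbf H$ lies in $\mathbf H^\circ$, so some $\Phi_{r_0}$ vanishes on
$\mathbf H$. Then the first alternative holds for almost all $r$. Both cases are
contradictions.
\end{proof}

\begin{lemma}\label{lem:cheb}
Let $F'/F$ be a Galois extension of number fields, of bounded degree. Let
$b\ge1$ be an integer and $\Delta\geq 1$, and suppose that
$\log|b\disc F'|\le\Delta$. Every conjugacy class of $\Gal(F'/F)$ is the
Frobenius class of an unramified prime $\fq\nmid b$ with $N\fq\pl\Delta$.
\end{lemma}
\begin{proof}
We follow \cite{LO}. Note that $[F':\Q]\ll\Delta$. The Dirichlet series counting
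the prime powers in the class is a combination, with bounded coefficients, of
logarithmic derivatives of Hecke $L$-functions dividing $\zeta_{F'}$. By
Theorem~\ref{thm:Z}, we can move the contour in its Mellin inversion to
$\operatorname{Re}s=\theta':=(1+\theta)/2$, where the series is
$O(\Delta\log(2+|s|))$. If $\eta$ is the density of the class, this gives
\[
\sum_{\fq^j}(\log N\fq)\,e^{-N\fq^j/T}=\eta T+O(\Delta T^{\theta'}),
\]
with the usual bounded weights at ramified primes. The terms with $j\ge2$, with
$\fq\mid b\disc F'$, or with $N\fq>T^2$ contribute $O(\Delta^2\sqrt T)$. So some
other term occurs for a suitable $T\pl\Delta$.
\end{proof}

\begin{proposition}\label{prop:product}
Let $p_0$ be large enough, and fix $\ell>p_0$ with $\beta_\ell=\beta$. If a
subvariety $Z$ meeting $U$ is full at $\ell$, then the product of the primes
$p>p_0$ at which $Z$ is not full is $\pl\|Z\|$.
\end{proposition}
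\begin{proof}
Put $\Delta=\|Z\|$.

\emph{Step 1: reduction to a closed point.} Suppose that $\dim Z>0$. Let $V$ be
the normalization of $Z$ in the Galois extension with group $\Pi_\ell(Z)$. By
Lemma~\ref{lem:covers}(3), it has a standard form $P(t,u)$ of size $\pl\Delta$.
Let $J(t)$ be a nonzero integral form of size $\pl\Delta$, divisible by
$\delta$, that vanishes on $Z\setminus U$ and on the singular locus of $Z$.
Choose a line of size $\pl\Delta$ transversal to the reduced hypersurface $J=0$.
By Zariski's theorem on the fundamental groups of hypersurface complements, the
absolutely irreducible factors of $P$ remain irreducible and distinct on this
line. So $P$ remains irreducible over $\Q$.

By Schinzel and Zannier \cite{SZ}, an irreducible polynomial in $\Z[T,u]$ of
size $\pl\Delta$ stays irreducible at an integer $T$ with $\log|T|\pl\Delta$. We
can arrange that $J(T)\ne0$: choose a small integer $n$ with $J(n)\neq0$, and
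first substitute $n+(|J(n)|+1)T$ for $T$. The point $z$ of $Z$ over this value
is a smooth point of $Z\cap U$, has size $\pl\Delta$, and satisfies
$\Pi_\ell(z)=\Pi_\ell(Z)$. Since $\Pi_p(z)\subset\Pi_p(Z)$, we may replace $Z$
by $z$.

\emph{Step 2: the abelian varieties.} Over an extension $F/\Q(z)$ of degree
bounded in terms of $g$ and $d$, the point $z$ gives principally polarized
abelian varieties $A_1,\dots,A_d$ with rational $12$-torsion. They are
semistable, and all their homomorphisms are defined over $F$. Their bad primes
divide $n_0$ or are primes where $z$ meets $D$, so they divide an integer $b$
with $\log b\pl\Delta$. We take for $F$ a field of definition of the level $12$
moduli points, which is unramified over $\Q(z)$ outside $6b$ once $b$ includes
all these primes. Then $[F:\Q]$ and $\log|\disc F(A_i[\ell])|$ are $\pl\Delta$.
So are the Faltings heights of the $A_i$, by \cite{Paz}.

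As $p_0>[F:\Q(z)]$, the image of $\Gal_F$ contains $\cN_\ell$. Hence
$\End A_i=\Z$, and $A_i$ and $A_j$ are not isogenous if $i$ and $j$ lie in
different blocks for $\ell$. As $p_0$ is large, $\Phi_r$ does not vanish on
$\Spg_{2g}(\F_\ell)$. By Lemma~\ref{lem:cheb}, there is a good prime $\fq_i$ of
norm $\pl\Delta$ at which the value $\phi_i\in\Z$ of $\Phi_r$ on the Frobenius
of $A_i$ is nonzero modulo $\ell$. The Weil bounds give $0<|\phi_i|\pl\Delta$.
We may therefore ignore the primes dividing $\prod_i\phi_i\,N\fq_i$.

\emph{Step 3: the remaining primes give subgroups.} Suppose that $z$ is not full
at a remaining prime $p$. We claim that there are indices $i,j$, equal or in
different blocks for $\ell$, and a subgroup $M_p\subset(A_i\times A_j)[p]$ with
two properties: it is defined over an extension of $F$ of degree at most $r$,
and it is not the $p$-primary part of the kernel of any isogeny from
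$A_i\times A_j$ to itself.

Suppose first that $p$ is exceptional for some $A_i$. By Lemma~\ref{lem:groups},
over such an extension $A_i[p]$ has a nonzero proper submodule $M$ or a
nonscalar endomorphism. Take $j=i$, and take $M\oplus0$ or the graph of the
endomorphism. Neither has the form $A_i[p]\otimes W$ with $W\subset\F_p^2$.

Otherwise, the elements of $p$-power order in the image of $\Gal_F$ generate a
proper subgroup of $\cN_p$ surjecting onto each factor of $S_p^d$. It has fewer
than $\beta$ blocks, so one of them contains indices $i,j$ from different blocks
for $\ell$. The image of $\Gal_F$ normalizes the corresponding twisted diagonal,
so $A_i[p]$ and $A_j[p]$ are projectively isomorphic. They have the same
multiplier, so they become isomorphic over an extension of degree at most $2$.
Take the graph of an isomorphism, noting that $\End(A_i\times A_j)=\Z\times\Z$.

\emph{Step 4: the isogeny theorem.} Let $\mathcal S$ be a finite set of primes
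as in Step~3, all with the same $(i,j)$. The quotient of $A_i\times A_j$ by
$\bigoplus_{p\in\mathcal S}M_p$ is defined over an extension of $F$ of degree at
most $r^{\#\mathcal S}$. By \cite[Th\'eor\`eme 1.4]{GR}, it has an isogeny to
$A_i\times A_j$ of degree at most $C(r^{\#\mathcal S}\Delta)^C$. By the second
property of $M_p$, every $p\in\mathcal S$ divides this degree. The primes
$p\le r^{2C}$ have bounded product. If $\mathcal S$ contains none of them, we
get $\prod_{p\in\mathcal S}p^{1/2}\le C\Delta^C$.
\end{proof}

\section{The descent}\label{sec:descent}

\begin{proposition}\label{prop:descent}
Let $p_0$ be large enough. Let $x$ be one of the points $\mathbf x_i$, let
$Z\ni x$ be a subvariety of positive dimension, and let $p>p_0$. If $Z$ is full
at $p$ and $x$ is not, then $x$ lies on a subvariety $Z'\subsetneq Z$ with
$\|Z'\|\pl p\|Z\|$.
\end{proposition}
\begin{proof}
Put $\Delta=p\|Z\|$, $m=\dim Z$ and $H=\Pi_p(x)$. By (S3) we may assume that $x$
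is a smooth point of $Z$. Then $Z$ is geometrically irreducible, and
$\Pi_p(Z)=H\cdot\Pi_p^{\geo}(Z)$.

\emph{Step 1: $\Pi_p^{\geo}(Z)$ contains $\cN_p$.} The intersection of these two
groups is normal in $\Pi_p(Z)$. As $H$ permutes the simple factors of $\cN_p$
transitively, the intersection is $\cN_p$ or trivial. In the second case
$\Pi_p^{\geo}(Z)$ has order prime to $p$ and commutes with $\cN_p$. Then $H$
contains a Sylow $p$-subgroup of $\Pi_p(Z)$ together with all its conjugates. So
$H\supset\cN_p$, contrary to the hypothesis.

\emph{Step 2: a divisor of small degree.} Let $(B,a)$ be the pair given by
Proposition~\ref{prop:ram}. On $Y=Y_H$, consider the part
\[
E=\sum_{w\mid B,\ e_w\mid a}e_ww
\]
of $\pi^*B$. The coset $H$ gives a point $y\in Y(\Q)$ above $x$. Let $V$ be the
normalization of the component of $\pi^{-1}(Z)$ through $y$. That component is
smooth at $y$, so $y\in V(\Q)$ and $V$ is geometrically integral. It has size
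$\pl\Delta$ by Lemma~\ref{lem:covers}. We claim that on $V$
\begin{equation}\label{eq:small}
L^{m-1}\cdot E\le2c\,p^{-1/4}L^m.
\end{equation}
Cut $Z$ by $m-1$ general hyperplanes. Consider a branch of the resulting curve
at a point of $B$, inside a small polydisc of $X(\CC)$, and a nearby point $z$
of the branch lying in $U$. By Step~1, the fiber of $V$ over $z$ is a union of
$\cN_p$-orbits in the fiber $\Pi_p/H$ of $Y$. Let $\gamma$ be the loop around
$B$ in the polydisc. As $z$ tends to $B$, a point of the fiber tends to a
divisor $w$ for which $e_w$ is the length of its $\gamma$-orbit. So it tends to
$E$ exactly when it is fixed by $\gamma^a$.

Up to conjugacy, $\gamma^a$ belongs to a fixed finite set of nontrivial elements
of the topological monodromy group. By Step~1 and Lemma~\ref{lem:centralize}, it
does not centralize $\cN_p$, once $p_0$ is large. By Lemma~\ref{lem:fixed}, it
fixes a proportion at most $2p^{-1/4}$ of the fiber of $V$. Summing over the
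branches gives $L^{m-1}\cdot E\le2p^{-1/4}L^{m-1}\cdot\pi^*B$. This implies
\eqref{eq:small}, since $cL-\pi^*B$ is nef.

\emph{Step 3: an auxiliary section.} Fix an integer $s\ge2/\kappa$. For large
$p_0$, \eqref{eq:small} and Lemma~\ref{lem:exists} give $k\pl\Delta$ such that
$H^0(V,kL-jE)\ne0$, where $j=sk$. Some form $F$ of bounded size vanishes on $B$
and not on $Z$, and $jE\le\dv(F^j)$. So Lemma~\ref{lem:basis} gives a nonzero
section $f$ in this space, of size $\pl\Delta$.

\emph{Step 4: divisibility.} Choose coprime integer coordinates for $x$, and
evaluate sections at the corresponding rational point of the cone above $y$. Let
$Q$ be the product of the primes $q\ne p$ in $\Sigma(x,B,a)$. By
Lemmas~\ref{lem:covers} and~\ref{lem:basis}, the bundle $k_1L-E$ on $Y$ is
generated by $\dim X+1$ sections $b_\lambda$ of size $\pl p$. By
Lemma~\ref{lem:integral}, we may scale them to be integral over
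$\Z[x_0,\dots,x_N]$.

We show that each prime $q\mid Q$ divides the integer $b_\lambda(y)$. Let
$\mathcal O$ be the strict henselization of the model of $X$ at the reduction of
$x$ modulo $q$. Let $\varpi\in\mathcal O$ be an equation of $B$, and let $x_i$
be a coordinate that is nonzero at this point. By Abhyankar's lemma, the
normalization of $\mathcal O$ in $Y$ is a product of rings
$\mathcal O[\varpi^{1/e}]$. The point $y$ maps one of them to the ring of
integers of $\Q_q^{\mathrm{ur}}$, and the image of $\varpi$ has valuation $a$.
So $e\mid a$, and the divisor $\varpi^{1/e}=0$ lies in the closure of $E$. The
element $b_\lambda/x_i^{k_1}$ of $\mathcal O[\varpi^{1/e}]$ is therefore
divisible by $\varpi^{1/e}$, as required.

On $V$, the sections $x_i^kb_\lambda^j$ generate $(k+jk_1)L-jE$. Apply
Lemma~\ref{lem:integral} to these generators and each $fx_i^{jk_1}$, and also to
the generators $x_i^k$ of $kL$ and $f$. As the coordinates of $x$ are coprime,
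we get an integer $n\ge1$ with $\log n\pl\Delta$ such that
\[
nf(y)\in Q^{sk}\Z,\qquad |f(y)|\le n\,e^{kh(x)}.
\]

\emph{Step 5: conclusion.} If $f(y)=0$, then $x$ lies on a component of the
image of $\dv(f)$. This is a proper subvariety of $Z$, of size $\pl\Delta$ by
(S1) and (S2). If $f(y)\ne0$, then Proposition~\ref{prop:ram} gives
\[
sk\bigl(\kappa h(x)-\log p\bigr)\le sk\log Q\le kh(x)+2\log n.
\]
Since $s\kappa\ge2$, this yields $h(x)\pl\Delta$, and we take $Z'=\{x\}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p_0$ as required above, and then $\ell>p_0$ with $\beta_\ell=\beta$. The
variety $X$ is full at $\ell$. By Proposition~\ref{prop:descent}, the points
$\mathbf x_i$ that are not full at $\ell$ lie on proper subvarieties of bounded
size. There are finitely many such subvarieties, by Northcott's theorem, and
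each contains finitely many of the $\mathbf x_i$. We discard these points.

Let $x$ be one of the remaining points, and let $p_1<p_2<\cdots$ be the primes
greater than $p_0$ at which $x$ is not full. We bound their number independently
of $x$. Suppose that, for some bounded index $n$, we have found a subvariety
$Z\ni x$ with
\begin{equation}\label{eq:induction}
\|Z\|\pl p_n.
\end{equation}
We start with $Z=X$ and $n=1$.

If $x$ is a singular point of $Z$, then (S3) gives a subvariety of smaller
dimension satisfying \eqref{eq:induction}. Otherwise $Z$ is full at $\ell$,
because $x$ is. By Proposition~\ref{prop:product}, the product of the primes
$p>p_0$ at which $Z$ is not full is at most $p_n^{e}$, for a bounded integer
$e$. If our list has fewer than $n+e$ primes, we are done. If not, $Z$ is full
at one of $p_{n+1},\dots,p_{n+e}$, since their product exceeds $p_n^e$. In
particular $Z\ne\{x\}$, so $\dim Z>0$. Proposition~\ref{prop:descent} now gives
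a subvariety of smaller dimension that satisfies \eqref{eq:induction} with $n+e$
in place of $n$.

The dimension drops at most $\dim X$ times, so all the indices and implied
constants remain bounded. Thus the number of primes $p>p_0$ at which
$\mathbf x_i$ is not full is bounded independently of $i$. These include all the
exceptional primes $p>p_0$ of $\xi_i$, whose number tends to infinity. This
contradiction proves the theorem.
\end{proof}

\section{Origin of the ideas}

The starting point is the method of Furio and Lombardo, as presented in
\cite[\S2]{APZB}: a level structure restricts the inertia at a prime where the
moduli point meets the boundary, and so restricts the intersection multiplicity
there. For us the restriction holds on all but a small part of the boundary of
the cover, and Section~\ref{sec:descent} deals with that part.

Vojta's inequality was applied to level structures on abelian varieties by
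Abramovich and V\'arilly-Alvarado \cite{AVA}. Brunebarbe's theorem is used at a
fixed level in \cite{Tur}, as it is here. Fixed point ratios in symplectic
groups were used to study one-parameter families in \cite{EEHK}.
Lemma~\ref{lem:exists} is an effective variant of Siu's criterion for bigness.
Steps 2--4 of Proposition~\ref{prop:product} follow the method of Masser and
W\"ustholz \cite{MW}, together with the use of a Frobenius element with
independent eigenvalues, which goes back to Serre and appears in \cite{Zyw}.
Lowering the dimension with primes of increasing size, while controlling
degrees, is familiar from work on the Andr\'e--Oort conjecture such as
\cite{EY}. To our knowledge, Proposition~\ref{prop:descent} and its use with the
exceptional primes of the point itself are new.

\end{document}
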